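\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathrm D}
\newcommand{\bA}{\mathbf A}
\newcommand{\bM}{\mathbf M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\ho}{\mathrm{hom}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\newcommand{\ex}[1]{\left\langle #1\right\rangle}
\newcommand{\nm}[2]{\big\|#1\big\|_{(#2)}}
\newcommand{\var}[1]{\mathrm{var}\left[#1\right]}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

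\title[Gaussian concentration for the corrector]
{Gaussian concentration for the corrector equation in stochastic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider linear elliptic equations in divergence form in dimensions $d\ge2$,
with stationary, not necessarily symmetric coefficients of finite range of
dependence. We show that spatial averages of the energy density of the corrector
satisfy a Bernstein inequality at the scale of the central limit theorem, and that
the gradient and the flux of the corrector are sub-Gaussian against every
square-integrable test function. Earlier bounds at this scale missed the Gaussian
exponent. Our estimates are uniform in the massive term and have no logarithm in
dimension two. For the energy density we also find the sharp constant in the
exponent, over the whole range of moderate deviations. The results apply to
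Poisson random inclusions.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the tails of spatial averages of the corrector in stochastic
homogenization. Let $A$ be a stationary, ergodic and uniformly elliptic coefficient
field on $\R^d$. The qualitative theory of Kozlov \cite{K} and of Papanicolaou and
Varadhan \cite{PV} rests on the corrector $\phi$ in a direction $\xi$ and on its
modification $\phi_T$ by a massive term:
\begin{equation}\label{corr}
-\nabla\cdot A(\xi+\nabla\phi)=0,\qquad
T^{-1}\phi_T-\nabla\cdot A(\xi+\nabla\phi_T)=0 .
\end{equation}
We mark with a prime the corresponding objects for the transpose $A^*$ and a
direction $\xi'$. The homogenized coefficient $\xi'\cdot A_\ho\xi$ is approximated
by spatial averages of the energy density
\[
\cE_T:=T^{-1}\phi_T'\phi_T+(\xi'+\nabla\phi_T')\cdot A(\xi+\nabla\phi_T).
\]
Gloria and Otto \cite[Theorem~1]{GO17} proved, under a spectral gap assumption (SG)
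and for smooth averaging functions $\eta_L$ on $B_L$, that
\begin{equation}\label{old}
\var{\int\eta_L\cE_T}\lesssim
\begin{cases}L^{-2}\ln(2+\sqrt T/L),&d=2,\\ L^{-d},&d>2.\end{cases}
\end{equation}
Their main example, Poisson inclusions, also has a finite range of dependence.

For such ensembles much more is known. Building on \cite{AS}, Armstrong, Kuusi and
Mourrat \cite[Theorem~1]{AKM} showed for symmetric $A$ that if $\mathcal C$ is
$L^{d/2}$ times the centered average of the gradient, flux or energy density
against a heat kernel of scale $L$, then
\begin{equation}\label{olds}
\ex{\exp(|\mathcal C/C_s|^s)}\le2\qquad\text{for every }s<2 .
\end{equation}
Gloria and Otto \cite[Corollary~1]{GO15} obtained \eqref{olds} for the gradient and
flux of $\phi$ and $\phi_T$ without symmetry. Both works reach $s=2$ if $L^{d/2}$ is
replaced by a smaller power of $L$. See \cite{AKMbook,AK} for expositions and for
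other mixing conditions. The strongest bound we know of is due to Gloria and Otto
and is reported in the account of the state of the art in \cite[Section~1.1]{GQ}.
It controls, for averages of $\nabla\phi$, an exponential moment of
$\mathcal C^2/\log^{\alpha(d)}(2+|\mathcal C|)$ with $\alpha(d)>0$. To our
knowledge the endpoint $s=2$ at the scale $L^{-d/2}$ has remained open.

We prove this endpoint, for all $d\ge2$, uniformly in $T\le\infty$, and without
smoothness of the test functions. For the energy density the result reads
\begin{equation}\label{bern}
\PP\Big[\Big|\int\eta_L(\cE_T-\ex{\cE_T})\Big|\ge t\Big]
\le2\exp\big(-cL^d\min\{t^2,t\}\big),\qquad t>0,
\end{equation}
see Theorem~\ref{th1}. The gradient and the flux obey a Gaussian bound for all $t$
and all test functions in $L^2$, see Theorem~\ref{th2}. Theorem~\ref{th3} shows that
the variance gives the exact constant in the exponent of \eqref{bern} for
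$L^{-d/2}\ll t\ll1$, provided it is of order $L^{-d}$.

These theorems assume a finite range of dependence instead of (SG). Under (SG) alone
we do not determine the optimal tails. We only show, in the appendix, that the
logarithm in \eqref{old} can be removed.

Two ideas come from earlier work. The first is the approximate locality of the
homogenization commutator $(A-A_\ho)(\xi+\nabla\phi)$, see \cite{DGO,GO15} and the
related quantity $J$ of \cite{AKM}. The second is the control of solutions by their
weak norms \cite{BO,BGO}. What allows us to reach the endpoint is that we localize
on scales selected by the \emph{test function} $g$ in the Laplace transform. We
merge dyadic cubes until they carry a prescribed amount of $\int|g|^2$. The number
of cubes of a given size at which we stop is then bounded by a multiple of
$\|g\|_{L^2}^2$. The localization errors on these cubes form a quadratic expression
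in $\nabla\phi_T$, whose logarithmic Laplace transform is bounded by the number of
cubes. This gives an inequality for the best sub-Gaussian constant, and that
inequality buckles.

\medskip
We use the following notation:
\begin{itemize}
\item $\ex{\cdot}$ is the expectation, $\Lambda(V):=\ln\ex{e^V}$, and
$\nm{V}{p}:=\ex{|V|^p}^{1/p}$ for $p\ge2$;
\item $\|\cdot\|_U$ is the norm of $L^2(U)$, and $\|\cdot\|$ that of $L^2(\R^d)$;
\item $c$, $C$ and the constants in $\lesssim$ depend only on $d$ and the
ellipticity constant $\lambda$, unless a further dependence is indicated;
\item for $\ell\in\{1,2,4,\dots\}$, $\cQ_\ell$ is the set of cubes
$\ell(z+[0,1)^d)$, $z\in\Z^d$; the side of a cube $Q$ is always called $\ell$,
and $kQ$ is its concentric dilate.
\end{itemize}

\section{Main results}

\subsection{General framework}

Coefficient fields are measurable maps $A:\R^d\to\R^{d\times d}$ with
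$|A\zeta|\le|\zeta|$ and $\zeta\cdot A\zeta\ge\lambda|\zeta|^2$. Let $\cF(U)$ be the
$\sigma$-algebra generated by $A|_U$. Outside Proposition~\ref{propSG} and the
appendix we assume:
\begin{itemize}
\item[(FR)] the law of $A$ is invariant under translations of $\R^d$, and $\cF(U)$
and $\cF(V)$ are independent whenever $\mathrm{dist}(U,V)\ge1$.
\end{itemize}
Poisson inclusions satisfy (FR) after a change of scale.

Fix unit vectors $\xi,\xi'$. For $1\le T<\infty$ we set
\[
\DD u:=(T^{-1/2}u,\nabla u),\qquad \bA:=\mathrm{diag}(1,A),\qquad
E_T:=(0,\xi)+\DD\phi_T,
\]
and $\bA_\ho:=\mathrm{diag}(1,A_\ho)$. The second equation in \eqref{corr} says that
$\int\DD v\cdot\bA E_T=0$ for all test functions $v$, and
$\cE_T=E_T'\cdot\bA E_T$. We let $E_\infty:=(0,\xi+\nabla\phi)$ and define
$\cE_\infty$ accordingly.

We recall some standard facts, see \cite{PV} and \cite[Lemmas~2.2 and~2.7]{GO17}.
The field $E_T$ is stationary, $\ex{E_T}=(0,\xi)$, and $\ex{|E_T|^2}\lesssim1$. For
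$T<\infty$ the norm of $E_T$ on unit cubes is bounded by a deterministic constant
$C_T$. As $T\uparrow\infty$ we have $\ex{|E_T-E_\infty|^2}\to0$. Finally, $A_\ho$ is
$\lambda$-elliptic and bounded by $1/\lambda$.

\subsection{Statement of the main results}

For a bounded, compactly supported function $\eta$ we write
\[
[\eta]^2:=\sum_{Q\in\cQ_1}\|\eta\|^2_{L^\infty(Q)},\qquad
\cE_T(\eta):=\int\eta\,(\cE_T-\ex{\cE_T}).
\]

\begin{theo}\label{th1}
Assume (FR). There are $c,C>0$ such that for all $T\in[1,\infty]$ and all compactly
supported $\eta$ with $\|\eta\|_{L^\infty}\le c$,
\begin{equation}\label{e:th1}
\ex{\exp\cE_T(\eta)}\le\exp\big(C[\eta]^2\big).
\end{equation}
In particular, if $L\ge1$ and $|\eta_L|\lesssim L^{-d}\mathbf 1_{B_L}$, then
\eqref{bern} holds and $\var{\cE_T(\eta_L)}\lesssim L^{-d}$.
\end{theo}

For the quantities that are linear in the corrector there is no restriction on the
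amplitude of the test function.

\begin{theo}\label{th2}
Assume (FR). For all $T\in[1,\infty]$ and all compactly supported
$g,h\in L^2(\R^d)^{1+d}$,
\[
\ex{\exp\int\Big(g\cdot(E_T-\ex{E_T})+h\cdot(\bA E_T-\ex{\bA E_T})\Big)}
\le\exp\big(C\|g\|^2+C\|h\|^2\big).
\]
In particular, for the gradient and the flux, \eqref{olds} holds with $s=2$.
\end{theo}

By density and Fatou's lemma this extends to all $g,h\in L^2$. The next corollary is
of interest for $d=2$, where \cite{AKM,GO15} require $s<2$.

\begin{corollary}\label{cor}
Assume (FR). Let $\omega_2(t):=\ln(2+t)$, and $\omega_d:=1$ for $d>2$. For
$1\le T<\infty$ and $x\in\R^d$,
\[
\ex{\exp\Big(\frac{c}{\omega_d(T)}\int_{B_1}\phi_T^2\Big)}\le2,\qquad
\ex{\exp\Big(\frac{c}{\omega_d(|x|)}\int_{B_1(x)}\Big|\phi-\fint_{B_1}\phi\Big|^2\Big)}\le2 .
\]
\end{corollary}

The third theorem gives the sharp form of \eqref{e:th1} for small amplitudes.

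\begin{theo}\label{th3}
Assume (FR). For every $\e>0$ there is $c_\e=c_\e(d,\lambda)>0$ such that for all
$T\in[1,\infty]$ and all compactly supported $\eta$ with
$\|\eta\|_{L^\infty}\le c_\e$,
\begin{equation}\label{e:th3}
\Big|\ln\ex{\exp\cE_T(\eta)}-\tfrac12\var{\cE_T(\eta)}\Big|\le\e[\eta]^2 .
\end{equation}
Consequently, let $|\eta_L|\lesssim L^{-d}\mathbf 1_{B_L}$, let $T=T(L)$ be
arbitrary, and suppose that $\sigma_L^2:=\var{\cE_T(\eta_L)}$ satisfies
$\liminf_{L\to\infty} L^d\sigma_L^2>0$. If $t_L\to\infty$ and $t_L=o(L^{d/2})$, then
\[
\lim_{L\to\infty}t_L^{-2}\ln\PP\big[\pm\cE_T(\eta_L)\ge t_L\sigma_L\big]=-\tfrac12 .
\]
\end{theo}

Thus, unless the variance degenerates, the Gaussian part of \eqref{bern} is attained
throughout the range of moderate deviations. We do not claim that the rate in
\eqref{bern} is sharp for $t\gg1$. We close with an elementary complement under the
original hypothesis of \cite{GO17}.

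\begin{prop}\label{propSG}
Under the assumptions of \cite[Theorem~1]{GO17}, the left side of \eqref{old} is at
most $CL^{-d}$ also for $d=2$, for all $L\ge1$ and $T\gg1$. Here $C$ also depends
on the constants in (SG).
\end{prop}

\subsection{Structure of the proofs and auxiliary results}

By Fatou's lemma it suffices to prove Theorems~\ref{th1} and~\ref{th2} for
$T<\infty$. From now on we fix such a $T$, and write $E:=E_T$ and
$f:=|\DD\phi_T|+1$.

\subsubsection*{Results from the literature}
Let $\Phi=(\phi_1,\dots,\phi_d)$ be the correctors (with $T=\infty$) in the
coordinate directions, and let $\sigma$ be the flux corrector of
\cite[Lemma~1]{GNO}. Set
\[
N_R:=\Big(\fint_{B_R}\Big|(\Phi,\sigma)-\fint_{B_R}(\Phi,\sigma)\Big|^2\Big)^{1/2}.
\]
We use two known results from quantitative homogenization.
\begin{itemize}
\item[(K1)] Under (FR), $\nm{N_R}{p}\lesssim p\,R^{1/2}$ for all $R\ge1$ and
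$p\ge2$. This is a weak form of \cite[Corollary~2]{GO15} with $s=1$, which has
$\ln^{1/2}(2+R)$ in place of $R^{1/2}$. For symmetric $A$ see also
\cite[Chapters~4 and~6]{AKMbook}.
\item[(K2)] There is $c>0$ with the following property. Let
$r_*:=\inf\{\rho:\ N_R\le cR\text{ for all }R\ge\rho\}$. If
$\nabla\cdot A\nabla h=0$ in $B_R$ and $r_*\le\rho\le R$, then some $b\in\R^d$
satisfies
\[
\fint_{B_\rho}|\nabla h-(\Id+\nabla\Phi)b|^2\lesssim\frac\rho R\fint_{B_R}|\nabla h|^2,
\qquad |b|^2\lesssim\fint_{B_R}|\nabla h|^2 .
\]
This is \cite[Theorem~1]{GNO} with $\alpha=\frac12$.
\end{itemize}
By (K1) and a union bound over dyadic radii,
$\PP[r_*>\rho]\lesssim\exp(-c\sqrt\rho)$.

\subsubsection*{Local variables}
For a dyadic cube $Q$ we write $\ex{\cdot}_Q:=\ex{\,\cdot\,|\,\cF(3Q)}$. A random
variable $V_Q$ is \emph{local} if it is $\cF(3Q)$-measurable. H\"older's inequality
reads
\begin{equation}\label{hold}
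\Lambda\Big(\sum_iV_i\Big)\le\sum_i\theta_i\Lambda(V_i/\theta_i)
\qquad\text{if }\theta_i>0,\ \sum_i\theta_i\le1 .
\end{equation}
By (FR), $\cQ_\ell$ splits into $4^d$ classes in each of which local variables are
independent. Hence, for local $V_Q$ and finite $\cS\subset\cQ_\ell$,
\begin{equation}\label{FD}
\Lambda\Big(\sum_{Q\in\cS}V_Q\Big)\le4^{-d}\sum_{Q\in\cS}\Lambda(4^dV_Q).
\end{equation}
If in addition the $V_Q$ are centered and $\nm{V_Q}{p}\le b_Qp$ for all $p$, with
$b_Q\le c$, then expanding the exponential gives
\begin{equation}\label{FD2}
\Lambda\Big(\sum_{Q\in\cS}V_Q\Big)\lesssim\sum_{Q\in\cS}b_Q^2 .
\end{equation}

We call a family $(Z_Q)$ of non-negative random variables \emph{tame} if, for some
$c=c(d,\lambda)>0$,
\[
\Lambda\Big(c\sum_{Q\in\cS}Z_Q\Big)\le\#\cS
\qquad\text{for all $\ell$ and all finite }\cS\subset\cQ_\ell .
\]
The sum of two tame families is tame, and a tame family satisfies
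$\nm{Z_Q}{p}\lesssim p$. For local variables this moment bound implies tameness, by
\eqref{FD}. In particular $(\ex{Z_Q}_Q)$ is tame if $(Z_Q)$ is. The symbol $Z_Q$
denotes a tame family that may change from line to line.

Let $\cH(U)$ be the closed subspace of $L^2(U)^{1+d}$ formed by the fields $\DD u$
with $T^{-1}u-\nabla\cdot A\nabla u=0$ in $U$. Since $A|_{3Q}$ is
$\cF(3Q)$-measurable, $\ex{\phi_T}_Q$ solves the same equation as $\phi_T$ in $3Q$.
Therefore
\[
F_Q:=E-\ex{E}_Q\in\cH(3Q),\qquad\text{and we set}\qquad Y_Q:=\|F_Q\|_{2Q}.
\]

\subsubsection*{Four lemmas}
The first lemma is deterministic. Part (i) is Meyers' estimate, and part (ii) is a
variant of the inner regularity estimates of \cite{BO,BGO}.

\begin{lemma}\label{L1}
Let $u$ solve $T^{-1}u-\nabla\cdot A(\zeta+\nabla u)=0$, $\zeta\in\R^d$, on the sets
that appear below, and let $f_u:=|\DD u|+|\zeta|$.
\begin{itemize}
\item[(i)] There is $r=r(d,\lambda)\in(2,4]$ such that, with $q:=\frac{2d}{d+2}$,
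for every ball or cube $B$,
\[
\Big(\fint_Bf_u^r\Big)^{\frac1r}\lesssim\Big(\fint_{2B}f_u^2\Big)^{\frac12},\qquad
\Big(\fint_Bf_u^2\Big)^{\frac12}\lesssim\Big(\fint_{2B}f_u^q\Big)^{\frac1q}.
\]
\item[(ii)] For every dyadic cube $Q$ there is a linear map
$S_Q:L^2(3Q)^{1+d}\to\ell^2(\mathbb N)$, independent of $A$ and $u$ and with
Hilbert--Schmidt norm $\lesssim1$, such that
\[
\|\DD u\|_{2Q}\le|S_Q\DD u|+C|\zeta||Q|^{1/2}.
\]
\item[(iii)] Let $\delta\in(0,1)$ and let $U$ be a union of $n$ cubes of $\cQ_\ell$.
There is a union $U^+$ of at most $C_\delta n$ cubes of $\cQ_\ell$, independent of
$A$ and $u$, such that $\int_Uf_u^2\le\delta\int_{U^+}f_u^2$ for solutions on $\R^d$.
\end{itemize}
\end{lemma}

We call $\kappa\ge1$ \emph{admissible} if
\begin{equation}\label{kappa}
\Lambda\Big(\int g\cdot\DD\phi_T\Big)\le\kappa^2\|g\|^2
\qquad\text{for all compactly supported }g\in L^2(\R^d)^{1+d}.
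\end{equation}
Since \eqref{kappa} concerns all test functions, it controls the localization errors
jointly.

\begin{lemma}\label{L2}
If $\kappa$ is admissible, there is a tame family such that
\[
Y_Q^2\le\kappa^2Z_Q,\qquad\int_{2Q}f^2\le C|Q|+\kappa^2Z_Q .
\]
\end{lemma}

Next, let $W$ be a random function supported in a fixed bounded set, with
$\ex{\int|W|}<\infty$. Put
\[
W(Q):=\int_QW,\qquad R_Q:=W(Q)-\ex{W(Q)}_Q .
\]
If $\ell\ge2$ and $P$ runs over the $2^d$ children of $Q$, then $3P\subset3Q$, and so
\begin{equation}\label{Delta}
\Delta_Q:=\sum_PR_P-R_Q=\sum_P\ex{R_P}_Q\qquad\text{is local and centered.}
\end{equation}

\begin{lemma}[stopping]\label{L3}
Let the numbers $\mu_Q\ge0$ vanish for cubes that do not meet some bounded set, and
satisfy $\mu_Q^2=\sum_P\mu_P^2$ (sum over the children). Put
$\mu^2:=\sum_{\cQ_1}\mu_Q^2$. Assume that for some $K>0$, some
$\gamma=\gamma(d,\lambda)>0$ and a tame family,
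\[
|R_Q|\le K\ell^{-\gamma}\mu_QZ_Q\qquad\text{for all dyadic }Q .
\]
Then there is $c_0>0$ such that for every dyadic $\ell_0\ge1$,
\[
\max_{Q\in\cQ_{\ell_0}}\mu_Q\le\frac{c_0\ell_0^\gamma}K
\quad\Longrightarrow\quad
\Lambda\Big(\sum_{Q\in\cQ_{\ell_0}}R_Q\Big)\lesssim K^2\ell_0^{-2\gamma}\mu^2 .
\]
\end{lemma}

The last lemma supplies the factor $\ell^{-\gamma}$. It is the only place where
(K1) and (K2) are used. Let $\bM:=\mathrm{diag}(1,\Id+\nabla\Phi)$, so that
$\ex{\bM}=\Id$ and $\ex{\bA\bM}=\bA_\ho$. We consider two kinds of random test
fields $\Theta$.
\begin{itemize}
\item[(a)] $\Theta:=(\bA-\bA_\ho)^*g$ with $g\in L^2$, and $\mu_Q:=\|g\|_Q$.
\item[(b)] $\Theta:=\eta(\bA^*E'-w)$ with $w:=\ex{\bM^*\bA^*E'}$, and
$\mu_Q:=[\eta\mathbf 1_Q]$. In this case we assume that some $\kappa\lesssim1$ is
admissible for $A^*$. Note that $|w|\lesssim1$.
\end{itemize}
In both cases $\ex{\bM^*\Theta}=0$ almost everywhere in $\R^d$.

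\begin{lemma}\label{L4}
There is $\gamma=\gamma(d,\lambda)\in(0,d(1-\frac2r)]$ such that, in cases (a) and
(b), for some tame family,
\[
\Big|\int_Q\ex{\Theta}_Q\cdot F\Big|\le\ell^{-\gamma}\mu_QZ_Q^{1/2}\|F\|_{2Q}
\qquad\text{for all dyadic $Q$ and all }F\in\cH(2Q).
\]
\end{lemma}

We shall also use Caccioppoli's inequality. For $u$ as in Lemma~\ref{L1}, a cut-off
function $\chi$ and $a\in\R$, we test the equation with $\chi^2(u-a)$ and use
$u(u-a)\ge\frac12u^2-\frac12a^2$. This gives
\begin{equation}\label{cacc}
\|\chi\DD u\|\lesssim\|(u-a)\nabla\chi\|+(T^{-1/2}|a|+|\zeta|)\|\chi\| ,
\end{equation}
also for $T=\infty$.

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{th2}}

We write
\[
X(g):=\int g\cdot\Big((\bA-\bA_\ho)E-\ex{(\bA-\bA_\ho)E}\Big)
\]
for the centered commutator. The proof has four steps.

\step{1} Some $\kappa<\infty$, possibly depending on $T$, is admissible.

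Take $W=g\cdot\DD\phi_T$. Applying \eqref{cacc} with $a=0$ and $\zeta=0$ on $d$
nested cubes gives
$\|F_Q\|_Q\le C_T\ell^{-d}\|F_Q\|_{3Q}\le C_T\ell^{-1}$. Thus $|R_Q|$ and
$|\Delta_Q|$ are at most $C_T\ell^{-1}\|g\|_Q$. Moreover $|W(Q)|\le C_T\|g\|_Q$ for
$Q\in\cQ_1$. By \eqref{Delta},
\[
\int W=\sum_{Q\in\cQ_1}\ex{W(Q)}_Q+\sum_{\ell\ge2}\sum_{Q\in\cQ_\ell}\Delta_Q .
\]
By \eqref{FD} and Hoeffding's lemma for bounded centered variables, the sum $V_\ell$
at level $\ell$ satisfies $\Lambda(tV_\ell)\le C_Tt^2\ell^{-2}\|g\|^2$ for all $t$.
We conclude by \eqref{hold} with weights $1/(2\ell)$.

\step{2} Reduction to the commutator.

Given a compactly supported $g\in L^2$, let $v\in H^1(\R^d)$ solve
$\int\DD\psi\cdot(\bA_\ho^*\DD v+g)=0$ for all $\psi\in H^1(\R^d)$. Then
$\|\DD v\|\lesssim\|g\|$. Since $T<\infty$, $v$ and $\nabla v$ decay exponentially,
so we may take $\psi=\phi_T$. We also have $\int\DD v\cdot\bA_\ho(0,\xi)=0$ and
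$\int\DD v\cdot\bA E=0$. Hence
\begin{equation}\label{mult}
\int g\cdot\DD\phi_T=\int\DD v\cdot(\bA-\bA_\ho)E=X(\DD v),
\end{equation}
the last equality because the left side is centered. By truncation of $\DD v$ and
Fatou's lemma, a bound $\Lambda(X(g))\le K^2\|g\|^2$ for all compactly supported $g$
implies that $\max\{1,CK\}$ is admissible.

\step{3} Let $\delta\in(0,1)$, let $\ell_0$ be dyadic, and let
$\kappa\ge\ell_0^{d/2}$ be admissible. We claim that for all compactly supported $g$,
\begin{equation}\label{buckle}
\Lambda\big(\tfrac13X(g)\big)\le
\Big((C\delta+C_\delta\ell_0^{-2\gamma})\kappa^2+C_{\ell_0}\kappa^{4/3}\Big)\|g\|^2 .
\end{equation}

Take $W=g\cdot(\bA-\bA_\ho)E$ and $\mu_Q=\|g\|_Q$. With $\Theta$ as in case (a) we
have $\ex{\Theta}_Q=\Theta$ on $Q$ and $R_Q=\int_Q\Theta\cdot F_Q$. Lemmas~\ref{L4}
and~\ref{L2} and Young's inequality give
\begin{equation}\label{Ra}
|R_Q|\le\kappa\ell^{-\gamma}\mu_QZ_Q .
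\end{equation}
Let $\tau:=c_0\ell_0^\gamma/\kappa$, and let $U$ be the union of the cubes
$Q\in\cQ_{\ell_0}$ with $\mu_Q>\tau$. Their number $n$ satisfies
\[
n\le\tau^{-2}\|g\|^2\lesssim\kappa^2\ell_0^{-2\gamma}\|g\|^2 .
\]
We split $X(g)=V_1+V_2+V_3$, where
\[
V_1:=X(g\mathbf 1_U),\qquad V_2:=\sum R_Q,\qquad
V_3:=\sum\big(\ex{W(Q)}_Q-\ex{W(Q)}\big),
\]
and the sums run over the cubes of $\cQ_{\ell_0}$ outside $U$.

For $V_1$, Lemma~\ref{L1}(iii) and Young's inequality yield, for a small constant $c$,
\[
\Big|\int_UW\Big|\le C\sqrt\delta\,\|g\|\,\|f\|_{U^+}
\le C\delta\kappa^2\|g\|^2+c\kappa^{-2}\int_{U^+}f^2 .
\]
Since $\ell_0^d\le\kappa^2$, Lemma~\ref{L2} gives
$\Lambda(c\kappa^{-2}\int_{U^+}f^2)\le C_\delta n$. Jensen's inequality handles the
expectation of $\int_UW$, and we obtain
\[
\Lambda(V_1)\le(C\delta+C_\delta\ell_0^{-2\gamma})\kappa^2\|g\|^2 .
\]

For $V_2$ we apply Lemma~\ref{L3} to $g\mathbf 1_{\R^d\setminus U}$, which also
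satisfies \eqref{Ra}. This gives
$\Lambda(V_2)\lesssim\kappa^2\ell_0^{-2\gamma}\|g\|^2$.

For $V_3$, fix $Q\in\cQ_{\ell_0}$ outside $U$ and put $H:=\|f\|_Q$, so that
$|W(Q)|\lesssim\mu_QH$. We have $\nm{H}{2}\lesssim\ell_0^{d/2}$ by stationarity, and
$\ex{\exp(cH^2/\kappa^2)}\lesssim1$ by Lemma~\ref{L2}. Hence
\[
\nm{H}{4}\le\nm{H}{2}^{1/3}\nm{H}{8}^{2/3}\le C_{\ell_0}\kappa^{2/3}.
\]
For $V:=4^d(\ex{W(Q)}_Q-\ex{W(Q)})$, the bound $\kappa\mu_Q\le c_0\ell_0^\gamma$
implies $\ex{e^{2|V|}}\le C_{\ell_0}$. As $V$ is centered,
\[
\Lambda(V)\le\ex{V^2e^{|V|}}\le\nm{V}{4}^2\ex{e^{2|V|}}^{1/2}
\le C_{\ell_0}\kappa^{4/3}\mu_Q^2 .
\]
By \eqref{FD}, $\Lambda(V_3)\le C_{\ell_0}\kappa^{4/3}\|g\|^2$. Now \eqref{buckle}
follows from \eqref{hold}.

\step{4} Buckling.

Let $\kappa$ be the smallest admissible constant, which exists by Step~1. By Steps~2
and~3, either $\kappa\le\ell_0^{d/2}$ or
\[
\kappa^2\le(C\delta+C_\delta\ell_0^{-2\gamma})\kappa^2+C_{\ell_0}\kappa^{4/3}.
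\]
We choose first $\delta$ and then $\ell_0$, depending only on $d$ and $\lambda$, so
that the bracket is at most $\frac12$. In both cases $\kappa\lesssim1$. Applying
\eqref{buckle} with $\max\{\kappa,\ell_0^{d/2}\}$ then gives
\begin{equation}\label{Xbound}
\Lambda(X(g))\lesssim\|g\|^2 .
\end{equation}
The theorem follows from \eqref{kappa}, \eqref{Xbound} and
$\bA E=(\bA-\bA_\ho)E+\bA_\ho E$. \qed

\subsection{Proof of Theorem~\ref{th1}}

By Theorem~\ref{th2}, some $\kappa\lesssim1$ is admissible for both $A$ and $A^*$.
Let $w$ be as in case (b), and let $w'$ be the vector obtained by exchanging the
roles of $(A,\xi)$ and $(A^*,\xi')$. We set
\[
W:=\eta\,(E'\cdot\bA E-w\cdot E-w'\cdot E'),\qquad\mu_Q:=[\eta\mathbf 1_Q].
\]

\step{1} Proof that
\begin{equation}\label{Rb}
|R_Q|\le\ell^{-\gamma}\mu_QZ_Q .
\end{equation}

Let $\hat W$ be defined like $W$, with $\ex{E}_Q$ and $\ex{E'}_Q$ in place of $E$
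and $E'$. Then $\hat W(Q)$ is local, and on $Q$,
\[
W-\hat W=\eta(\bA^*\ex{E'}_Q-w)\cdot F_Q+\eta(\bA\ex{E}_Q-w')\cdot F_Q'
+\eta F_Q'\cdot\bA F_Q .
\]
By Lemma~\ref{L4} in case (b), for $A$ and for $A^*$, the integrals over $Q$ of the
first two terms are at most $\ell^{-\gamma}\mu_QZ_Q^{1/2}(Y_Q+Y_Q')$. For the third
term we use H\"older's inequality and Lemma~\ref{L1}(i). Since
$\frac r{r-2}\ge2$, we have $\|\eta\|_{L^{r/(r-2)}(Q)}\le\mu_Q$, and thus
\[
\int_Q|\eta||F_Q'||F_Q|\le\mu_Q\|F_Q'\|_{L^r(Q)}\|F_Q\|_{L^r(Q)}
\lesssim\mu_Q|Q|^{\frac2r-1}Y_Q'Y_Q .
\]
With Lemma~\ref{L2} we get $|W(Q)-\hat W(Q)|\le\ell^{-\gamma}\mu_QZ_Q$. As
$\hat W(Q)$ is local, $|R_Q|\le\ell^{-\gamma}\mu_Q(Z_Q+\ex{Z_Q}_Q)$, which is
\eqref{Rb}.

\step{2} Conclusion.

We have
\[
\cE_T(\eta)=\sum_{Q\in\cQ_1}R_Q+\sum_{Q\in\cQ_1}\big(\ex{W(Q)}_Q-\ex{W(Q)}\big)
+\int\eta w\cdot\DD\phi_T+\int\eta w'\cdot\DD\phi_T' .
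\]
If $\|\eta\|_{L^\infty}$ is small enough, each of these four terms $V$ satisfies
$\Lambda(4V)\lesssim[\eta]^2$. For the first this follows from \eqref{Rb} and
Lemma~\ref{L3} with $\ell_0=1$. For the second it follows from \eqref{FD2}, because
$\nm{W(Q)}{p}\lesssim p\mu_Q$ on unit cubes by Lemma~\ref{L2}. For the last two it
follows from Theorem~\ref{th2} and $\|\eta\|\le[\eta]$. Now \eqref{hold} gives
\eqref{e:th1}.

Finally, $[\eta_L]^2\lesssim L^{-d}$. Markov's inequality and \eqref{e:th1} for
$\eta=\pm cL^d\min\{t,1\}\eta_L$, with $c$ small, give \eqref{bern}. Integration in
$t$ gives the variance bound. \qed

\subsection{Proof of Corollary~\ref{cor}}

Let $\varrho$ be $|B_1|^{-1}\mathbf 1_{B_1}$ or
$|B_1|^{-1}(\mathbf 1_{B_1(x)}-\mathbf 1_{B_1})$, and let
$v:=(T^{-1}-\triangle)^{-1}\varrho$. Then
$\int\varrho\phi_T=\int\DD v\cdot\DD\phi_T$. By Plancherel's identity, $\|\DD v\|^2$
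is a constant times $\int|\hat\varrho(k)|^2(T^{-1}+|k|^2)^{-1}dk$. This is
$\lesssim\omega_d(T)$ in the first case and $\lesssim\omega_d(|x|)$ in the second.
Theorem~\ref{th2} thus controls the averages. Poincar\'e's inequality and
Lemma~\ref{L2} control the oscillation on unit balls. For the second estimate we let
$T\uparrow\infty$. \qed

\subsection{Proof of Theorem~\ref{th3}}

We may assume $T<\infty$. Indeed, Theorem~\ref{th1} for $\pm2\eta$ provides the
uniform integrability needed to pass to the limit in \eqref{e:th3}. Let
$\e<\frac12$. It suffices to prove \eqref{e:th3} with $C\e$ in place of $\e$.

\step{1} We construct centered $X_0$ and $X_1$ with $\cE_T(\eta)=X_0+X_1$ and
\begin{align}
\Lambda(tX_1)&\lesssim\e^2t^2[\eta]^2&&\text{for }|t|\le1/\e,\label{X1}\\
\big|\Lambda(tX_0)-\tfrac{t^2}2\var{X_0}\big|&\le\e[\eta]^2&&\text{for }|t|\le2 .
\label{X0}
\end{align}

Call a centered variable negligible if it satisfies the bound in \eqref{X1} for
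$|t|\le6/\e$. By \eqref{hold}, $X_1$ may be any sum of six negligible terms. We
choose in this order: a dyadic $\ell$ with $\ell^{-\gamma}\le\e$, a large integer
$n$, a small $\tau$, and $c_\e\le\tau\ell^{-d/2}$ small.

Let $W$ be as in the proof of Theorem~\ref{th1}. By \eqref{mult},
\[
\cE_T(\eta)=\int(W-\ex W)+X(h)+X'(h'),
\]
where $h=\DD v$ corresponds to $g=\eta w$, and $X'(h')$ is the analogue for $A^*$.
The map $g\mapsto\DD v$ is a Fourier multiplier that satisfies Mikhlin's condition
uniformly in $T$. Hence $\|h\|\lesssim[\eta]$ and
$\int|h|^4\lesssim c_\e^2[\eta]^2$. It follows that
\[
\sum_{Q\in\cQ_\ell:\ \|h\|_Q>\tau}\|h\|_Q^2\le\tau^{-2}\ell^d\int|h|^4\le\e^2[\eta]^2
\]
for $c_\e$ small. We remove from $h$ its restriction to these cubes and to the cubes
outside a large ball, and we do the same for $h'$. By \eqref{Xbound} the two removed
parts are negligible.

To each of the three integrals that remain we apply Lemma~\ref{L3} with
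$\ell_0=\ell$, using \eqref{Ra} or \eqref{Rb}. For $\tau$ small, the three sums
$\sum_{\cQ_\ell}R_Q$ are negligible. What is left is a finite sum
$\sum_{\cQ_\ell}V_Q$ of local centered variables. By Lemma~\ref{L2},
\[
\nm{V_Q}{p}\le C_\ell\,p\,\nu_Q,\qquad\text{with }\nu_Q\le3\tau
\text{ and }\sum\nu_Q^2\lesssim[\eta]^2 .
\]

We now use Bernstein's blocking method. Consider the cubes $\ell(z+[0,1)^d)$ for
which some coordinate of $z$ is congruent to $j$, $j+1$ or $j+2$ modulo $n$. For a
suitable $j$ they contribute $\lesssim[\eta]^2/n$ to $\sum\nu_Q^2$. By \eqref{FD2},
the sum of $V_Q$ over these cubes is negligible if $n$ is large and $\tau$ is small.

Let $X_0$ be the sum over all other cubes. These form blocks of at most $n^d$ cubes,
and the block sums $V_B$ are independent by (FR). With
$\nu_B^2:=\sum_{Q\subset B}\nu_Q^2$, Taylor's formula gives
\[
\big|\Lambda(tV_B)-\tfrac{t^2}2\var{V_B}\big|\le C_{\ell,n}\nu_B^3
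\le C_{\ell,n}\tau\nu_B^2\qquad\text{for }|t|\le2 .
\]
Summing over the blocks yields \eqref{X0} for $\tau$ small.

\step{2} Conclusion.

By \eqref{X1}, $\var{X_1}\lesssim\e^2[\eta]^2$, and by \eqref{e:th1},
$\var{\cE_T(\eta)}\lesssim[\eta]^2$. So the variances of $\cE_T(\eta)$ and $X_0$
differ by at most $C\e[\eta]^2$. By \eqref{hold},
\begin{align*}
\Lambda(\cE_T(\eta))&\le(1-\e)\Lambda\big(\tfrac1{1-\e}X_0\big)
+\e\Lambda\big(\tfrac1\e X_1\big),\\
\Lambda\big((1-\e)X_0\big)&\le(1-\e)\Lambda(\cE_T(\eta))
+\e\Lambda\big(-\tfrac{1-\e}\e X_1\big).
\end{align*}
Inserting \eqref{X1} and \eqref{X0} proves \eqref{e:th3}.

For $s\in\R$, take $\eta=st_L\eta_L/\sigma_L$. Then $\|\eta\|_{L^\infty}\to0$ and
$[\eta]^2=O(t_L^2)$, so that $t_L^{-2}\Lambda(\cE_T(\eta))\to s^2/2$. The last
assertion follows from the G\"artner--Ellis theorem \cite[Theorem~2.3.6]{DZ}. \qed

\section{Proofs of the auxiliary results}

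\subsection{Proof of Lemma~\ref{L1}}

\step{1} Proof of (i).

We use \eqref{cacc} with $a=\fint_{2B}u$, for which
$T^{-1/2}|a|\le\fint_{2B}f_u$. The Sobolev--Poincar\'e inequality then gives the
second estimate. Gehring's lemma \cite[Chapter~V]{Gi} gives the first.

\step{2} Proof of (ii).

By scaling, which only changes the value of $T$, we may assume $\ell=1$. Let
$a:=\fint_{3Q}u$ and $K_j:=(3-2^{-j})Q$ for $j\ge0$. Divide $K_{j+1}$ into
$(m2^j)^d$ congruent cubes, and let $\Pi_j$ be the operator of averaging over these
cubes. By \eqref{cacc} and Poincar\'e's inequality on the small cubes,
\[
\|\DD u\|_{K_j}\le\frac Cm\|\DD u\|_{K_{j+1}}+C2^j\|\Pi_j(u-a)\|_{K_{j+1}}
+C(T^{-1/2}|a|+|\zeta|).
\]
Fix $m$ such that $C/m\le\theta:=2^{-d-3}$. Iteration and the Cauchy--Schwarz
inequality give
\[
\|\DD u\|_{2Q}\lesssim|\zeta|+
\Big(T^{-1}a^2+\sum_{j\ge0}(4\theta)^{2j}\|\Pi_j(u-a)\|_{K_{j+1}}^2\Big)^{1/2}.
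\]
The map $\DD u\mapsto T^{-1/2}a$ is linear, of norm $\lesssim1$ and of rank one. By
Poincar\'e's inequality on $3Q$, the map $\DD u\mapsto\Pi_j(u-a)$ has norm
$\lesssim1$, and its rank is at most $(m2^j)^d$. We extend these maps by zero on the
orthogonal complement of $\{\DD u:u\in H^1(3Q)\}$, and let $S_Q$ be their direct sum
with the above weights. Its squared Hilbert--Schmidt norm is
$\lesssim1+\sum_j(4\theta)^{2j}2^{jd}\lesssim1$.

\step{3} Proof of (iii).

Let $\beta>0$ be small. For $x\in U$, let $\rho_x$ be the largest $\rho$ with
$|U\cap B_\rho(x)|\ge\beta|B_\rho|$. Then $\rho_x\ge\sqrt d\,\ell$, and the radii
$\rho_x$ are bounded. Vitali's lemma gives disjoint balls $B^i=B_{\rho_{x_i}}(x_i)$
such that the balls $5B^i$ cover $U$. By construction,
$\sum_i|B^i|\le|U|/\beta$ and $|U\cap5B^i|\le\beta|5B^i|$.

Let $U^+$ be the union of the cubes of $\cQ_\ell$ that meet $\bigcup_i20B^i$. Then
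$|U^+|\le21^d|U|/\beta$. By H\"older's inequality and (i),
\[
\int_{U\cap5B^i}f_u^2\lesssim\beta^{1-\frac2r}|B^i|\Big(\fint_{20B^i}f_u^q\Big)^{\frac2q}
\lesssim\beta^{1-\frac2r}\int_{B^i}\big(\mathcal M(f_u^q\mathbf 1_{U^+})\big)^{\frac2q},
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. We sum over $i$, use
that $\mathcal M$ is bounded on $L^{2/q}$, and choose $\beta$ in terms of $\delta$.
\qed

\subsection{Proof of Lemma~\ref{L2}}

Let $H_Q:=|S_Q\DD\phi_T|$. By Lemma~\ref{L1}(ii),
\[
Y_Q\le H_Q+\ex{H_Q}_Q,\qquad\|f\|_{2Q}\le H_Q+C|Q|^{1/2}.
\]
So it suffices to show that $(H_Q^2/\kappa^2)$ is tame. We use Gaussian
linearization, as in \cite{HKZ}.

Let $\cS\subset\cQ_\ell$ be finite. Let $G_Q$, $Q\in\cS$, be independent sequences of
i.i.d.\ standard Gaussians, independent of $A$, with expectation $\mathbb E_G$. Since
$S_Q$ is Hilbert--Schmidt, $g:=\sum_{\cS}S_Q^*G_Q$ is almost surely a compactly
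supported $L^2$ function, and $\|g\|^2\le3^d\sum_{\cS}\|S_Q^*G_Q\|^2$. For
$\theta>0$, Fubini's theorem and \eqref{kappa} give
\[
\ex{\exp\Big(\frac\theta2\sum_{\cS}H_Q^2\Big)}
=\mathbb E_G\ex{\exp\Big(\sqrt\theta\int g\cdot\DD\phi_T\Big)}
\le\prod_{Q\in\cS}\mathbb E_G\exp\big(3^d\theta\kappa^2\|S_Q^*G_Q\|^2\big).
\]
If $s_i$ are the singular values of $S_Q$, the corresponding factor equals
$\prod_i(1-2\cdot3^d\theta\kappa^2s_i^2)^{-1/2}$. Since $\sum_is_i^2\lesssim1$, this
is at most $e$ for $\theta=c/\kappa^2$ with $c$ small. \qed

\subsection{Proof of Lemma~\ref{L3}}

Put $\tau:=c_0\ell_0^\gamma/K$. Call a cube of side $\ell\ge\ell_0$ \emph{light} if
$\mu_Q\le\tau$. All cubes of $\cQ_{\ell_0}$ are light, and for $\ell>\ell_0$ the
children of a light cube are light. Let $\cS_\ell$ be the set of light cubes of side
$\ell$ whose parent is not light. These parents are disjoint, so
\begin{equation}\label{count}
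\#\cS_\ell\le2^d\tau^{-2}\mu^2\lesssim K^2\ell_0^{-2\gamma}\mu^2 .
\end{equation}
By \eqref{Delta} and induction on the dyadic number $\ell_1\ge\ell_0$,
\[
\sum_{Q\in\cQ_{\ell_0}}R_Q=
\sum_{\ell_0<\ell\le\ell_1}\ \sum_{\substack{Q\in\cQ_\ell\\ \text{light}}}\Delta_Q
+\sum_{\ell_0\le\ell<\ell_1}\ \sum_{Q\in\cS_\ell}R_Q
+\sum_{\substack{Q\in\cQ_{\ell_1}\\ \text{light}}}R_Q .
\]
For large $\ell_1$ the last sum has at most $2^d$ non-zero terms, and it tends to
zero in expectation of its absolute value.

Let $\theta_\ell:=c_1(\ell_0/\ell)^\gamma$, where $c_1$ is such that
$2\sum_{\ell\ge\ell_0}\theta_\ell=1$. For a light cube $Q\in\cQ_\ell$ put
\[
b_Q:=\theta_\ell^{-1}K\ell^{-\gamma}\mu_Q=\frac{K\mu_Q}{c_1\ell_0^\gamma}
\le\frac{c_0}{c_1}.
\]
Then $\nm{\theta_\ell^{-1}\Delta_Q}{p}\lesssim pb_Q$ and
$\theta_\ell^{-1}|R_Q|\le b_QZ_Q$. If $c_0$ is small, \eqref{FD2} and tameness give,
respectively,
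\[
\Lambda\Big(\theta_\ell^{-1}\sum_{\substack{Q\in\cQ_\ell\\ \text{light}}}\Delta_Q\Big)
\lesssim K^2\ell_0^{-2\gamma}\mu^2,\qquad
\Lambda\Big(\theta_\ell^{-1}\sum_{Q\in\cS_\ell}R_Q\Big)\le\#\cS_\ell .
\]
We conclude by \eqref{count}, \eqref{hold} and Fatou's lemma. \qed

\subsection{Proof of Lemma~\ref{L4}}

Let $\epsilon_Q$ be the norm of the orthogonal projection of $\mathbf 1_Q\Theta$ onto
$\cH(2Q)$, that is,
\[
\epsilon_Q:=\sup\Big\{\int_Q\Theta\cdot F:\ F\in\cH(2Q),\ \|F\|_{2Q}\le1\Big\}.
\]
The projection is $\cF(3Q)$-measurable. By Jensen's inequality, the same quantity
for $\ex{\Theta}_Q$ is at most the local variable $\ex{\epsilon_Q}_Q$. It is
therefore enough to prove
\begin{equation}\label{goal}
\nm{\epsilon_Q}{p}\lesssim p^{1/2}\ell^{-\gamma}\mu_Q\qquad\text{for all }p\ge2 .
\end{equation}
We shall prove, for some $\gamma_0=\gamma_0(d)>0$, the two bounds
\begin{align}
\nm{\epsilon_Q}{p}\le\nm{\,\|\Theta\|_Q}{p}&\lesssim p^{1/r}\mu_Q,\label{crude}\\
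\nm{\epsilon_Q}{p}&\lesssim p^3\ell^{-\gamma_0}\mu_Q .\label{fine}
\end{align}
Since $r>2$, a weighted geometric mean of these bounds gives \eqref{goal}.

\step{1} Proof of \eqref{crude}.

Case (a) is clear. In case (b), let $P$ be a unit cube, and let $P^+\supset P$ be a
dyadic cube with $p\le|P^+|\le2^dp$. Lemmas~\ref{L1}(i) and~\ref{L2} for $A^*$ give
\[
\int_Pf'^2\le\Big(\int_{P^+}f'^r\Big)^{\frac2r}
\lesssim|P^+|^{\frac2r-1}\int_{2P^+}f'^2\lesssim p^{\frac2r-1}(p+Z_{P^+}).
\]
Hence $\nm{\,\|E'\|_P}{p}\lesssim p^{1/r}$. Minkowski's inequality in $L^{p/2}$,
applied to the sum over the unit cubes in $Q$, gives \eqref{crude}.

For bounded $\ell$, \eqref{fine} follows from \eqref{crude}. The same holds if
$T\le\ell$, because then \eqref{cacc} with $a=0$ gives
$\|F\|_Q\lesssim\ell^{-1/2}\|F\|_{2Q}$ for $F\in\cH(2Q)$. So we assume that $\ell$ is
large and $T>\ell$. Let $m$ be the largest power of $2$ with $m^{2d+10}\le\ell$.

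\step{2} Approximation by correctors.

Below, $Q'$ runs over the cubes of $\cQ_{m^2}$ contained in $Q$, and
$I(U):=\int_U\bM^*\Theta$. Let $\mathcal O$ be the event that
$r_*(A(\cdot+x))\le m^2$ for the center $x$ of every $Q'$. We claim that on
$\mathcal O$,
\begin{equation}\label{two}
\epsilon_Q\lesssim m^{-1}\|\Theta\|_Q+\Big(\sum_{Q'}|Q'|^{-1}|I(Q')|^2\Big)^{1/2}.
\end{equation}

Let $F=\DD u\in\cH(2Q)$ with $\|F\|_{2Q}\le1$. For a cube $Q'$ with center $x$, set
$B:=B_{m^4}(x)\subset2Q$ and $e_{Q'}:=\fint_B|F|^2+\fint_{Q'}|F|^2$. Then
$\sum_{Q'}|Q'|e_{Q'}\lesssim1$. Let $h$ solve $\nabla\cdot A\nabla h=0$ in $B$ with
$h=u$ on $\partial B$. Since $-\nabla\cdot A\nabla(u-h)=-T^{-1}u$, the energy
estimate and Poincar\'e's inequality give
$\|\nabla(u-h)\|_B\lesssim m^4T^{-1/2}\|F\|_B$. As $T>m^{2d+10}$, this yields
\[
\fint_{Q'}|\nabla(u-h)|^2\lesssim m^{2d+8}T^{-1}e_{Q'}\le m^{-2}e_{Q'},
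\qquad\fint_B|\nabla h|^2\lesssim e_{Q'} .
\]
We apply (K2) to $h$ with $\rho=\sqrt d\,m^2$ and $R=m^4$. We also replace the first
component $T^{-1/2}u$ of $F$ by its average on $Q'$. By Poincar\'e's inequality, the
mean square error of this replacement is $\lesssim m^4T^{-1}e_{Q'}$. Together this
produces $b_{Q'}\in\R^{1+d}$ with
\[
\fint_{Q'}|F-\bM b_{Q'}|^2\lesssim m^{-2}e_{Q'},\qquad|b_{Q'}|^2\lesssim e_{Q'} .
\]
Now \eqref{two} follows from the Cauchy--Schwarz inequality.

Furthermore $\PP[\mathcal O^c]\lesssim\ell^de^{-cm}\lesssim e^{-cm/2}$. By
\eqref{crude},
\begin{equation}\label{bad}
\nm{\epsilon_Q\mathbf 1_{\mathcal O^c}}{p}\le
\nm{\epsilon_Q}{2p}\,\PP[\mathcal O^c]^{\frac1{2p}}\lesssim p^2m^{-1}\mu_Q .
\end{equation}

\step{3} Proof that
\begin{equation}\label{Ibound}
\nm{I(Q')}{p}\lesssim p^3m^{-1/2}|Q'|^{1/2}\mu_{Q'} .
\end{equation}

Let $P$ be a dyadic cube of side $k$, and let $u:=\Phi-\fint_{3P}\Phi$. The
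components of $u-\ex{u}_P$ are $A$-harmonic in $3P$. We apply \eqref{cacc} with
$T=\infty$ to $u$ and to $u-\ex{u}_P$, and use (K1). This gives
\begin{equation}\label{Mb}
\nm{\,\|\bM\|_P}{p}\lesssim p|P|^{1/2},\qquad
\nm{\,\|\bM-\ex{\bM}_P\|_P}{p}\lesssim pk^{-1/2}|P|^{1/2}.
\end{equation}

Now let $P$ run over the cubes of $\cQ_m$ in $Q'$. Each $I(P)$ is centered, since
$\ex{\bM^*\Theta}=0$. By \eqref{crude} and \eqref{Mb},
$\nm{I(P)}{p}\lesssim p^2|P|^{1/2}\mu_P$. Moreover $I(P)$ differs from the local
variable $\int_P\ex{\bM}_P^*\ex{\Theta}_P$ by
\[
\int_P(\bM-\ex{\bM}_P)^*\Theta+\int_P\ex{\bM}_P^*(\Theta-\ex{\Theta}_P).
\]
The first integral has $p$-th moment norm $\lesssim p^2m^{-1/2}|P|^{1/2}\mu_P$, again
by \eqref{crude} and \eqref{Mb}. The second vanishes in case (a). In case (b) it is
at most $\|\eta\ex{\bM}_P\|_P\,Y_P'$. By \eqref{Mb} on unit cubes, Jensen's and
Minkowski's inequalities, and Lemma~\ref{L2}, this has norm $\lesssim p^2\mu_P$.
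Since $m^{-1/2}|P|^{1/2}\ge1$, we find in both cases
\[
\nm{I(P)-\ex{I(P)}_P}{p}\lesssim p^2m^{-1/2}|P|^{1/2}\mu_P .
\]
By the Cauchy--Schwarz inequality, the sum over $P$ of these errors has norm
$\lesssim p^2m^{-1/2}|Q'|^{1/2}\mu_{Q'}$.

The variables $\ex{I(P)}_P$ are local and centered. The Marcinkiewicz--Zygmund
inequality, applied in each of the $4^d$ independent classes, gives
\[
\Big\|\sum_P\ex{I(P)}_P\Big\|_{(p)}\lesssim\sqrt p\,\Big(\sum_P\nm{I(P)}{p}^2\Big)^{1/2}
\lesssim p^3m^{-d/2}|Q'|^{1/2}\mu_{Q'} .
\]
This proves \eqref{Ibound}.

\medskip
Finally, \eqref{crude}, \eqref{two}, \eqref{bad}, \eqref{Ibound} and Minkowski's
inequality give $\nm{\epsilon_Q}{p}\lesssim p^3m^{-1/2}\mu_Q$. This is \eqref{fine}
with $\gamma_0=1/(4d+20)$. \qed

\appendix
\section{Proof of Proposition~\ref{propSG}}

In this appendix constants may depend on those in (SG). As in \cite{GO17}, we
normalize (SG) to read $\var{V}\lesssim\int\ex{(\mathrm{osc}_zV)^2}dz$, where
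$\mathrm{osc}_z$ is the oscillation with respect to $A|_{B_2(z)}$. Let
$V:=\int\eta_L\cE_T$. We use three facts from \cite{GO17}.
\begin{itemize}
\item All moments of $H_z:=\|E\|_{B_2(z)}+\|E'\|_{B_2(z)}$ are bounded uniformly in
$T$ (Proposition~1 there).
\item The region $|z|\le20L$ contributes $\lesssim L^{-d}$ to the integral. This is
the near-field computation in Step~2 of the proof of Theorem~1 there, with $20L$ in
place of $2L$.
\item Let $G_T$ be the Green function. For some $p>1$, the function
$k(y):=\ex{|\DD_x\nabla_yG_T(0,y)|^{2p}}^{1/p}$ satisfies
$\int_{R<|y|\le2R}k\lesssim R^{-d}$. This follows from Lemma~2.10 there and
stationarity, since $T^{-1/2}R^{1-d}e^{-cR/\sqrt T}\lesssim R^{-d}$.
\end{itemize}

Let $|z|>20L$, let $\tilde A=A$ outside $B_2(z)$, and put $F:=\tilde E-E$ and
$F':=\tilde E'-E'$. The energy estimate gives $\|F\|+\|F'\|\lesssim H_z$. Green's
representation formula then gives
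\[
\|F\|_{B_L}^2\lesssim H_z^2\int_{B_L}\int_{B_2(z)}|\DD_x\nabla_yG_T(x,y)|^2\,dy\,dx,
\]
and likewise for $F'$. On $B_L$ the energy density changes by
$E'\cdot\bA F+F'\cdot\bA(E+F)$. Hence
\[
|V(\tilde A)-V(A)|\lesssim L^{-d}\big(\|E\|_{B_L}+\|E'\|_{B_L}+H_z\big)
\big(\|F\|_{B_L}+\|F'\|_{B_L}\big).
\]
Let $k'$ be the analogue of $k$ for $A^*$. By H\"older's inequality in probability,
\[
\int_{|z|>20L}\ex{(\mathrm{osc}_zV)^2}dz
\lesssim L^{-d}\int_{B_L}\int_{|y-x|>L}(k+k')(y-x)\,dy\,dx\lesssim L^{-d}.
\]
Together with the near-field bound, this proves the proposition. \qed

\begin{thebibliography}{99}
\bibitem{AK} S.~Armstrong and T.~Kuusi, \emph{Elliptic homogenization from
qualitative to quantitative}, arXiv:2210.06488.
\bibitem{AKM} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat, \emph{The additive structure
of elliptic homogenization}, Invent. Math. 208 (2017); arXiv:1602.00512.
\bibitem{AKMbook} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat, \emph{Quantitative
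stochastic homogenization and large-scale regularity}, Grundlehren Math. Wiss. 352,
Springer, 2019.
\bibitem{AS} S.~Armstrong and C.~Smart, \emph{Quantitative stochastic homogenization
of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem{BGO} P.~Bella, A.~Giunti and F.~Otto, \emph{Quantitative stochastic
homogenization: local control of homogenization error through corrector}, in
Mathematics and Materials, IAS/Park City Math. Ser. 23, 2017.
\bibitem{BO} P.~Bella and F.~Otto, \emph{Corrector estimates for elliptic systems
with random periodic coefficients}, Multiscale Model. Simul. 14 (2016).
\bibitem{DZ} A.~Dembo and O.~Zeitouni, \emph{Large deviations techniques and
applications}, 2nd ed., Springer, 1998.
\bibitem{DGO} M.~Duerinckx, A.~Gloria and F.~Otto, \emph{The structure of
fluctuations in stochastic homogenization}, Comm. Math. Phys. 377 (2020).
\bibitem{Gi} M.~Giaquinta, \emph{Multiple integrals in the calculus of variations
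and nonlinear elliptic systems}, Princeton University Press, 1983.
\bibitem{GNO} A.~Gloria, S.~Neukamm and F.~Otto, \emph{A regularity theory for
random elliptic operators}, Milan J. Math. 88 (2020); arXiv:1409.2678.
\bibitem{GO17} A.~Gloria and F.~Otto, \emph{Quantitative results on the corrector
equation in stochastic homogenization}, J. Eur. Math. Soc. 19 (2017), 3489--3548.
Numbering as in arXiv:1409.0801.
\bibitem{GO15} A.~Gloria and F.~Otto, \emph{The corrector in stochastic
homogenization: optimal rates, stochastic integrability, and fluctuations},
arXiv:1510.08290.
\bibitem{GQ} A.~Gloria and S.~Qi, \emph{Moment bounds on correctors for the
degenerate random conductance model}, arXiv:2605.20115.
\bibitem{HKZ} D.~Hsu, S.~Kakade and T.~Zhang, \emph{A tail inequality for quadratic
forms of subgaussian random vectors}, Electron. Commun. Probab. 17 (2012).
\bibitem{K} S.~M.~Kozlov, \emph{The averaging of random operators}, Mat. Sb. 109
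(1979).
\bibitem{PV} G.~Papanicolaou and S.~R.~S.~Varadhan, \emph{Boundary value problems
with rapidly oscillating random coefficients}, in Random Fields (Esztergom, 1979),
North-Holland, 1981.
\end{thebibliography}

\end{document}
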